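\documentclass[10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\subjclass[2020]{14E08, 14C25, 14M15}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}

\title[Torsion orders of hypersurfaces of Grassmannians]{The torsion order of very general hypersurfaces of Grassmannian varieties}
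\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Yoshino deduced the stable irrationality of a very general hypersurface of degree $d$ in $\Gr_\CC(2,n)$ from that of a very general hypersurface of degree $d$ in $\PP^{2n-5}_\CC$. The failure of stable rationality can be measured by the torsion order, which divides $d!$ for large $n$ by an argument of Roitman.

We prove that this upper bound is attained. A very general hypersurface of degree $d$ in $\Gr_\CC(2,n)$ has torsion order exactly $d!$ if $d\geq5$, $d\neq8$, and $n$ exceeds a polynomial in $d$. In $\Gr_\CC(k,n)$ with $3\leq k\leq n-3$, the same holds for every $d\geq2$ once the dimension exceeds a constant times $d^2\log d$. The obstruction is a $p$-adic differential form that violates the maximum principle.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{Torsion orders and the rationality problem}
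Throughout, the degree of a hypersurface of a Grassmannian refers to the Pl\"ucker embedding. Our starting point is the following result, obtained by the motivic method.

\begin{proposition}[Yoshino \cite{Y24}]\label{prop:yoshino}
Let $n\geq4$. Stable irrationality of the very general hypersurface of degree $d$ in $\PP^{2n-5}_\CC$ implies stable irrationality of the very general hypersurface of degree $d$ in $\Gr_\CC(2,n)$.
\end{proposition}

The \textbf{torsion order} $\Tor(X)$ of a smooth projective complex variety $X$ is the least positive integer that kills the degree zero part of $\CH_0(X_L)$ for every field extension $L/\CC$. It is $\infty$ if there is no such integer. It is a stable birational invariant, it equals $1$ if $X$ is stably or retract rational, and it divides the degree of every dominant rational map $\PP^{\dim X}\dashrightarrow X$ (see \cite{CL17}, \cite{S21}, \cite[Section 1]{LZ25}).

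Roitman's argument shows that $\Tor(X)$ divides $d!$ for a Fano hypersurface of degree $d$ in projective space (\cite{R80}, \cite{CL17}). It also applies in large Grassmannians (Proposition \ref{prop:upper}). We show that the bound is optimal there.

\begin{theorem}[See Theorem \ref{thm:main}]\label{thm:intro}
There is an absolute constant $C_0$ with the following property. Let $2\leq k\leq n/2$, and let $X\subset\Gr_\CC(k,n)$ be a very general hypersurface of degree $d\geq2$. Then
\[
\Tor(X)=d!
\]
in each of the following cases:
\begin{enumerate}
\item[(a)] $k=2$, $n\geq C_0d^9$, $d\geq5$, and $d\neq8$;
\item[(b)] $k\geq3$ and $k(n-k)\geq C_0d^2\log d$.
\end{enumerate}
\end{theorem}

\begin{corollary}[See Corollary \ref{cor:unirational}]
In these cases $X$ is not retract rational, and every dominant rational map $\PP^{\dim X}\dashrightarrow X$ has degree divisible by $d!$.
\end{corollary}

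For fixed $d\geq5$ with $d\neq8$, the theorem covers all but finitely many Grassmannians other than projective spaces. We do not determine the torsion order below the stated dimensions, nor for $k=2$ and $d\in\{2,3,4,8\}$. For $k=2$ and $n\geq C_0d^9$, we prove that it is divisible by $2$, $6$, and $8!/2$ when $d=3$, $4$, and $8$, respectively. We obtain no lower bound for quadric sections of $\Gr_\CC(2,n)$.

\subsection{The difficulty of reaching the factorial}
Three problems have to be solved.
\begin{itemize}
\item[1.] The lower bounds for very general varieties in \cite{CL17}, \cite{S21}, \cite{LS24}, and \cite{LZ25} come from cyclic covers or diagonal forms of degree at most $d$. They detect prime powers up to $d$, whereas the $2$-part of $d!$ grows exponentially.
\item[2.] The obstruction must survive over an algebraically closed field. Hence any parameters that it uses must be coordinates on the hypersurface itself.
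\item[3.] These additional coordinates must not raise the degree of the equation above $d$.
\end{itemize}

\subsection{Divided power hypersurfaces}
Fix a prime $p\leq d$. We use the K\"ahler seminorm on differential forms over $p$-adic valued fields, studied by Temkin \cite{T14}. Suppose that a form is smaller on the boundary of a polydisc than at an interior point of a subvariety. We prove that the ratio bounds from below the order of that point in the Chow group. This is a quantitative counterpart of the use of forms in characteristic $p$ by Koll\'ar \cite{K95} and Totaro \cite{T16}.

The factorial comes from the identity
\begin{equation}\label{eq:basic}
\dd\Bigl(\sum_{l=1}^{e}w_l\frac{y^l}{l!}\Bigr)=w_1\,\dd y+\sum_{l=1}^{e}\frac{y^l}{l!}\bigl(\dd w_l+w_{l+1}\,\dd y\bigr),\qquad w_{e+1}=0.
\end{equation}
Where the left side vanishes, $|y|=1$, and $|w_l|\leq1$, the product of the forms $\dd w_l+w_{l+1}\dd y$ has seminorm at most $|e!|$. This solves the first problem. For the second, we substitute Fermat--Pfister forms, as used by Schreieder \cite{S21}, for the variables $y$, and we include high powers of all parameters among their arguments.

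For the third problem we use affine degenerations, as in \cite{LS24} and \cite{LZ25}. We lower the degree by giving different weights to the normal directions of a monomially embedded subvariety. That idea is taken from B\"ohning--von Bothmer--Pirutka--Zhang \cite{BBPZ26}, who build on Hotchkiss \cite{H26}. Copies of coordinates distributed among several groups, which we use for $k\geq3$, also appear in Liang--Xu \cite{LX26}.

\subsection{Earlier results on hypersurfaces of Grassmannian varieties}
Let $X\subset\Gr_\CC(k,n)$ be very general of degree $d$. The closest earlier results are the following.
\begin{itemize}
\item For $k=d=2$ and $n=4,5$, the variety $X$ is rational. For $(k,n,d)=(2,4,3)$ and $(2,5,3)$, it is stably irrational, by work of Hassett--Tschinkel and of Ottem. See the introduction of \cite{Y24} for references.
\item Very general hypersurfaces of degree at least $4$ in projective space are stably irrational in every positive dimension (\cite{H26}, \cite{BBPZ26}). So Proposition \ref{prop:yoshino}, which is reproved in \cite{Y25}, now gives stable irrationality for $k=2$, $n\geq4$, and $d\geq4$. It gives no information on $\Tor(X)$.
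\item Lange and Zhang \cite{LZ25} proved that $2$ divides $\Tor(X)$ if $d\geq4$ and $4\leq k(n-k)\leq(d+1)2^{d-4}$.
\end{itemize}

\subsection{Outline of the paper}
Section 2 relates the order of a point to seminorms of forms. Section 3 defines divided power hypersurfaces and estimates a form on them. Section 4 realizes them as limits of hypersurfaces of Grassmannians and proves the main theorem.

\section{K\"ahler seminorms and the order of a point}
Fix a prime $p$, and let $K=\overline{\Q}_p$ with its absolute value. All differential forms are relative to $K$.

\begin{definition}\label{def:norm}
We use the following terms.
\begin{itemize}
\item A \textbf{valued field} is an extension $L/K$ with a non-archimedean absolute value extending that of $K$.
\item For $\omega\in\Omega^e_L$, let $\|\omega\|$ be the infimum of $\max_i|c_i|$ over all finite presentations
\[
\omega=\sum_i c_i\dlog b_{i,1}\wedge\dots\wedge\dlog b_{i,e},\qquad c_i\in L,\ b_{i,j}\in L^*.
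\]
\item A \textbf{Gauss field of dimension $e$} is a valued field $F$ that is finite over a dense subfield $K(t_1,\dots,t_e)$ carrying the Gauss norm. We write $\dd t=\dd t_1\wedge\dots\wedge\dd t_e$.
\end{itemize}
\end{definition}

The seminorm is ultrametric and submultiplicative for wedge products. It satisfies $\|\dd b\|\leq|b|$, and it does not increase under extensions of valued fields.

Let $F$ be a Gauss field. The derivations $\partial/\partial t_i$ do not increase the Gauss norm, so they extend by continuity to the completion. On $F$ these extensions agree with the unique algebraic ones. Hence a wedge of $e$ logarithmic forms equals $g\,\dd t$ with $|g|\leq1$. It follows that
\begin{equation}\label{eq:gauss}
\|g\,\dd t\|=|g|\qquad(g\in F).
\end{equation}
The field $F(u)$ with the Gauss norm is a Gauss field of dimension $e+1$. For a finite extension $L/F$, we put $\Tr(g\,\dd t)=\Tr_{L/F}(g)\,\dd t$.

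\begin{lemma}\label{lem:trace}
Let $F$ be a Gauss field of dimension $e$, let $L/F$ be finite, and let $\omega\in\Omega^e_L$. Then $\|\Tr\omega\|\leq\max_v\|\omega\|_v$, where $v$ runs over the extensions of the absolute value to $L$.
\end{lemma}
\begin{proof}
Step 1. Let $\omega_0=\dlog b_1\wedge\dots\wedge\dlog b_e$. Over a Galois closure, the Milnor $K$-theory norm $N_{L/F}\{b_1,\dots,b_e\}$ becomes the sum of the conjugates of the symbol \cite[Section 7.3]{GS06}. Thus $\Tr\omega_0=\dlog N_{L/F}\{b_1,\dots,b_e\}$, and $\|\Tr\omega_0\|\leq1$.

Step 2. Let $c\in L$ satisfy $|c|_v\leq1$ for all $v$. We show that $\|\Tr(c\omega_0)\|\leq1$. Write $\omega_0=g\,\dd t$, and apply Step 1 to $\dlog(1+uc)\wedge\omega_0$ and $L(u)/F(u)$. Since $\dd c\wedge\omega_0=0$, the function
\[
\psi(u)=\Tr_{L(u)/F(u)}\frac{cg}{1+uc}
\]
has Gauss norm at most $1$. The polynomial $Q(u)=N_{L(u)/F(u)}(1+uc)$ has integral coefficients and $Q(0)=1$. So $Q\psi$ is a polynomial with integral coefficients. Its constant term is $\Tr(cg)$, which proves the claim.

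Step 3. As $|K^*|$ is dense in $\mathbb R_{>0}$, it suffices to prove $\|\Tr\omega\|\leq1$ when $\|\omega\|_v<1$ for all $v$. For each $v$, choose a presentation of $\omega$ whose coefficients $c_{v,i}$ satisfy $|c_{v,i}|_v<1$. By weak approximation, there are $\epsilon_v\in L$ with $\sum_v\epsilon_v=1$ such that $\epsilon_v$ is arbitrarily close to $1$ at $v$ and to $0$ at the other extensions. We may then assume that all $\epsilon_vc_{v,i}$ are integral at every extension. Step 2 applies to each term of $\omega=\sum_v\epsilon_v\omega$.
\end{proof}

For a point $P$ of $\A^D_K=\operatorname{Spec}K[x_1,\dots,x_D]$ over a valued field, put $|P|=\max_i|x_i(P)|$.

\begin{theorem}\label{thm:criterion}
Let $U\subset\A^D_K$ be a closed subscheme, $\eta$ a polynomial $e$-form on $\A^D_K$, and $\mu>0$. Assume that $\|P^*\eta\|\leq\mu$ for every point $P$ of $U$ over a valued field with $|P|=1$. Let $F$ be a Gauss field of dimension $e$, and let $\sigma\in U(F)$ satisfy $|\sigma|<1$. If $m[\sigma]=0$ in $\CH_0(U_F)$, then
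\[
|m|\cdot\|\sigma^*\eta\|\leq\mu .
\]
\end{theorem}
\begin{proof}
Let $F'=F(u_1,\dots,u_D)$ with the Gauss norm. For a positive integer $N$, put
\[
\eta_N=\eta\wedge\bigwedge_{i=1}^D\frac{\dd u_i}{1-u_ix_i^N}.
\]
For a closed point $P$ of $U_F$, let $\Psi_N(P)=\Tr_{F(P)(u)/F'}P^*\eta_N\in\Omega^{e+D}_{F'}$, and extend $\Psi_N$ linearly to zero-cycles. By \eqref{eq:gauss}, we have $\|\Psi_N(m\sigma)\|=|m|\cdot\|\sigma^*\eta\|$. The cycle $m\sigma$ is a finite sum of divisors $\dv(g)$ of rational functions on integral curves in $U_F$. So it is enough to show, for one such $g$, that $\|\Psi_N(\dv g)\|\leq\mu$ for all large $N$.

Let $\Gamma$ be the smooth projective model of the curve. The form $\dlog g\wedge\eta_N$ has top degree on $F(\Gamma)(u)$. We regard it as a rational $1$-form on $\Gamma_{F'}$ with values in the line $\Omega^{e+D}_{F'}$. By the residue theorem, the traces of its residues sum to zero. There are three kinds of possible poles.

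First, at a closed point $P$ of $\Gamma$ lying over $U_F$, the form $\eta_N$ is regular and the residue is $\ord_P(g)P^*\eta_N$. These points contribute $\Psi_N(\dv g)$.

Second, at each of the finitely many other closed points of $\Gamma$, some $x_i$ has a pole. There $\prod_i(1-u_ix_i^N)^{-1}$ vanishes to order at least $N$. For large $N$ these points contribute nothing.

Third, for each $i$ such that $x_i$ is nonconstant on $\Gamma$, the function $1-u_ix_i^N$ has a single zero. It is simple and lies over the generic point of $\Gamma$, and the other denominators are units there. Its residue field is $L_i=F(\Gamma)(u_j:j\neq i)$, which is a finite extension of $F'$ through $u_i=x_i^{-N}$. Put
\[
\Xi_i=\dlog g\wedge\eta\wedge\bigwedge_{j\neq i}\frac{\dd u_j}{1-u_jx_j^N}.
\]
This form has top degree on $L_i$, so $\dd(1-u_ix_i^N)\wedge\Xi_i=-x_i^N\dd u_i\wedge\Xi_i$. The residue is therefore $\pm x_i^{-N}\Xi_i$.

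Let $v$ extend the absolute value of $F'$ to $L_i$, and let $v_0$ be its restriction to $F(\Gamma)$. The reductions of $u_1,\dots,u_D$ are algebraically independent over the residue field of $F$. Hence $v_0$ extends the Gauss norm of $F(x_i)$, and $v$ is the Gauss extension of $v_0$. In particular, $|x_i|_{v_0}=1$, and $v_0$ belongs to a finite set that does not depend on $N$. We obtain
\[
\|x_i^{-N}\Xi_i\|_v\leq\|\eta\|_{v_0}\prod_j\max(1,|x_j|_{v_0})^{-N}.
\]
If all $|x_j|_{v_0}\leq1$, the right side is at most $\mu$ by assumption. Otherwise it tends to $0$ as $N\to\infty$. By Lemma \ref{lem:trace}, the trace of each residue of the third kind has seminorm at most $\mu$ for large $N$. This completes the proof.
\end{proof}

\section{Divided power hypersurfaces}
We now construct hypersurfaces to which Theorem \ref{thm:criterion} applies. Write $[h]=\{1,\dots,h\}$, $a^J=\prod_{j\in J}a_j$, and $y^{[l]}=y^l/l!$. The following lemma plays the role of the anisotropy of Pfister forms.

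\begin{lemma}\label{lem:pfister}
Let $a_j$ $(j\in[h])$ and $Y_J$ $(J\subset[h])$ be elements of a valued field with $|a_j|\leq1$ and $\max_J|Y_J|=1$. Let $q$ be a positive integer and $\phi=\sum_Ja^JY_J^q$. Then
\[
\|\dd a_1\wedge\dots\wedge\dd a_h\|\leq\max(|\phi|,|q|).
\]
\end{lemma}
\begin{proof}
For $0\leq l\leq h$ and $J\subset[h]\setminus[l]$, put
\[
\phi_{l,J}=\sum_{I\subset[l]}a^IY_{I\cup J}^q,\qquad \delta_l=\max\bigl(|q|,\max_J|\phi_{l,J}|\bigr).
\]
Then $\delta_0=1$ and $\delta_h=\max(|\phi|,|q|)$. The identity $\phi_{l,J}=\phi_{l-1,J}+a_l\phi_{l-1,J\cup\{l\}}$ shows that $\delta_l\leq\delta_{l-1}$.

We prove $\|\dd a_1\wedge\dots\wedge\dd a_l\|\leq\delta_l$ by induction on $l$. The step is clear if $\delta_l=\delta_{l-1}$. Otherwise $\delta_{l-1}>|q|$, and the same identity gives a set $J$ with $|\phi_{l-1,J\cup\{l\}}|=\delta_{l-1}$. Modulo $\dd a_1,\dots,\dd a_{l-1}$, we have
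\[
\phi_{l-1,J\cup\{l\}}\,\dd a_l\equiv\dd\phi_{l,J}-q\sum_{I\subset[l]}a^IY_{I\cup J}^{q-1}\,\dd Y_{I\cup J}.
\]
The right side has seminorm at most $\delta_l$. So in the wedge product we may replace $\dd a_l$ by a form of seminorm at most $\delta_l/\delta_{l-1}$.
\end{proof}

Fix integers $d\geq p$ and $h\geq1$, and put $s=\lfloor d/p\rfloor$. Note that
\begin{equation}\label{eq:legendre}
|p|^d\leq|d!|=|p^ss!|.
\end{equation}

\begin{definition}\label{def:datum}
A \textbf{datum} on $\A^D_\Q$ consists of the following.
\begin{itemize}
\item A system of polynomial coordinates, divided into $r$ \textbf{parameters} and $D-r$ \textbf{normal coordinates}. Let $\kappa=2^\lambda$ be the least power of $2$ with $\kappa\geq2rd$.
\item A set $\cC$ of normal coordinates, called the \textbf{core}, and a normal coordinate $y_*\notin\cC$.
\item A labelling of the parameters as the distinct variables
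\[
a_{i,j}\ (i\in[d],\,j\in[2h]),\qquad w_{i,l}\ (i\in[d],\,l\in[s]),\qquad w_{y,l}\ (y\in\cC,\,l\in[d-1]),
\]
together with the elements of a further set $B$.
\item For each $y\in\cC$, a coefficient $c_y$ that is either $0$ or a squarefree monomial in $B$, possibly $1$. The nonzero $c_y$ must be pairwise distinct. Put $\cE=\{y\in\cC\mid c_y=0\}$ and $\nu=\#\cE$.
\item A family $(Y_J)_{J\subset[2h]}$ whose nonzero members are the normal coordinates outside $\cC$ and the powers $x^\kappa$ of all parameters $x$, each occurring once. We call $J$ the \textbf{address} of $Y_J$.
\end{itemize}
The sets $\cC$ and $B$ may be empty. Put $\phi_i=\sum_Ja_i^JY_J^p$, where $a_i^J=\prod_{j\in J}a_{i,j}$, and put $z_i=\phi_i/p$. The \textbf{divided power hypersurface} $U\subset\A^D_K$ of the datum is the zero scheme of
\begin{equation}\label{eq:f}
f=y_*+\sum_{i=1}^d\sum_{l=1}^sw_{i,l}z_i^{[l]}+\sum_{y\in\cC}\Bigl(\sum_{l=1}^{d-1}w_{y,l}y^{[l]}+c_yy^{[d]}\Bigr).
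\end{equation}
\end{definition}

We attach an $r$-form to a datum. With the conventions $w_{i,s+1}=0$ and $w_{y,d}=c_y$, let
\[
\zeta_i=\sum_Ja_i^JY_J^{p-1}\dd Y_J,\qquad
\theta_{i,l}=\dd w_{i,l}+w_{i,l+1}\zeta_i,\qquad
\theta_{y,l}=\dd w_{y,l}+w_{y,l+1}\dd y,
\]
where $l\in[s]$ and $l\in[d-1]$, respectively. Define
\[
\alpha=\bigwedge_{i,j}\dd a_{i,j}\wedge\bigwedge_{b\in B}\dd b,\qquad
\eta=\alpha\wedge\bigwedge_{i,l}\theta_{i,l}\wedge\bigwedge_{y,l}\theta_{y,l}.
\]
We give the coordinates in $\cE$ the \textbf{radius} $\rho=|d|^{-1/(d-1)}\geq1$, and all other coordinates the radius $1$.

\begin{proposition}\label{prop:estimate}
With this notation, the following hold.
\begin{enumerate}
\item[(a)] Let $P$ be a point of $U$ over a valued field. Assume that the absolute value of each coordinate of $P$ is at most its radius, with equality for at least one coordinate. Then $\|P^*\eta\|\leq\rho^\nu|d!|$.
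\item[(b)] There are a Gauss field $F$ of dimension $r$ and a point $\sigma\in U(F)$ such that $|\sigma|<1$, $(\partial f/\partial y_*)(\sigma)\neq0$, and $\|\sigma^*\eta\|=|p|^{2r/\kappa}$.
\end{enumerate}
\end{proposition}
\begin{proof}
(a) We omit $P^*$ from the notation. Define a second seminorm $\|\cdot\|'$ as in Definition \ref{def:norm}, but allow the forms $\dd y$ with $y\in\cE$ as factors, besides logarithmic forms. It is again ultrametric and submultiplicative. Each such $\dd y$ occurs at most once in a nonzero wedge product, so
\[
\|\omega\|'\leq\|\omega\|\leq\rho^\nu\|\omega\|'.
\]
It therefore suffices to prove $\|\eta\|'\leq|d!|$.

The differentials of the coordinates, the $\zeta_i$, and all the forms $\theta$ satisfy $\|\cdot\|'\leq1$. Modulo the factors of $\alpha$, we have $\dd z_i\equiv\zeta_i$ and $\dd c_y\equiv0$. As in \eqref{eq:basic}, the equation $\dd f=0$ becomes
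\[
\sum_{i,l}z_i^{[l]}\theta_{i,l}+\sum_{y,l}y^{[l]}\theta_{y,l}\equiv-\dd y_*-\sum_iw_{i,1}\zeta_i-\sum_{y\in\cC}w_{y,1}\dd y .
\]
The right side satisfies $\|\cdot\|'\leq1$. Let $\Theta$ be the maximum of $1$, the $|z_i^{[l]}|$ with $l\in[s]$, and the $|y^{[l]}|$ with $y\in\cC$ and $l\in[d-1]$. If $\Theta>1$, we use the relation to replace in $\eta$ a factor $\theta$ whose coefficient has absolute value $\Theta$. In all cases we get
\begin{equation}\label{eq:theta}
\|\eta\|'\leq\|\alpha\|/\Theta,\qquad\|\alpha\|\leq1.
\end{equation}
We now distinguish which coordinate reaches its radius.

Case 1: $|y|=\rho$ for some $y\in\cE$. Then $\Theta\geq\rho^{d-1}/|(d-1)!|=1/|d!|$, and \eqref{eq:theta} gives the claim.

Case 2: $|y|=1$ for some $y\in\cC\setminus\cE$. Then $\Theta\geq1/|(d-1)!|$, that is, $|d|\leq|d!|\Theta$. The equation $f=0$ gives $|\sum_{y\in\cC}c_yy^d|\leq|d!|\Theta$. Apply Lemma \ref{lem:pfister} to this sum, with the variables $B$ and $q=d$. It gives $\|\alpha\|\leq|d!|\Theta$, and we conclude by \eqref{eq:theta}.

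Case 3: a parameter or a normal coordinate outside $\cC$ has absolute value $1$. Then $\max_J|Y_J|=1$. Put $\delta=\max(|p|,\max_i|\phi_i|)\leq1$. Lemma \ref{lem:pfister}, applied to each of $\phi_1,\dots,\phi_d$, gives $\|\alpha\|\leq\delta^d$. If $\delta=|p|$, we conclude by \eqref{eq:legendre}. Otherwise $|z_i|=\delta/|p|$ for some $i$, so $\Theta\geq\delta^s/|p^ss!|=\delta^s/|d!|$. Hence $\|\eta\|'\leq\delta^{d-s}|d!|\leq|d!|$.

(b) Let $\OO$ be the valuation ring of the completion of $K(t_1,\dots,t_r)$ for the Gauss norm. Choose $\varpi\in K$ with $\varpi^\kappa=p^2$. Give the parameters the values $\varpi t_1,\dots,\varpi t_r$, put $y_*=p^2u$, and set the other normal coordinates equal to $0$.

Then $Y_J\in p^2\OO[u]$. Hence $z_i$ and all $z_i^{[l]}$ with $l\geq1$ lie in $p^3\OO[u]$, and $f/p^2\equiv u\pmod p$. By Hensel's lemma, this polynomial has a simple root $u_0\in\OO$. The root defines a point $\sigma$ over the Gauss field $F=K(t_1,\dots,t_r,u_0)$, and $|\sigma|<1$.

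At $\sigma$ we have $\dd y=0$ for $y\in\cC$, and $\|\zeta_i\|\leq|p|^{2p}<|\varpi|$. So $\sigma^*\eta$ differs from $\pm\varpi^r\dd t$ by a form of seminorm less than $|\varpi|^r$. Now apply \eqref{eq:gauss}.
\end{proof}

\begin{theorem}\label{thm:model}
Let $\sigma\in U(F)$ be as in Proposition \ref{prop:estimate}(b). If a positive integer $m$ kills $[\sigma]\in\CH_0(U_F)$, then
\begin{equation}\label{eq:bound}
v_p(m)\geq v_p(d!)-\frac{\nu\,v_p(d)}{d-1}.
\end{equation}
\end{theorem}
\begin{proof}
Divide the coordinates in $\cE$ by an element of $K$ of absolute value $\rho$. Then Theorem \ref{thm:criterion} and Proposition \ref{prop:estimate} give $|m|\cdot|p|^{2r/\kappa}\leq\rho^\nu|d!|$. This is \eqref{eq:bound} up to an error of $2r/\kappa\leq1/d$. Both sides of \eqref{eq:bound} lie in $\frac1{d-1}\ZZ$, so the error can be dropped.
\end{proof}

\section{Application: Torsion orders of hypersurfaces in Grassmannian varieties}
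The notation below is fixed for the rest of the paper.
\begin{itemize}
\item Let $2\leq k\leq n/2$, $G=\Gr(k,n)$, and $D=k(n-k)$. The big cell $\A^D\subset G$ is the space of $k\times(n-k)$ matrices.
\item Let $\Lambda$ be the $\Q$-span of the minors of all sizes, including the empty minor $1$. A product of at most $d$ elements of $\Lambda$ is the restriction to $\A^D$ of a section of $\OO_G(d)$.
\item Let $X\subset G_\CC$ be a very general hypersurface of degree $d\geq2$. Precisely, the coefficients of its equation in a basis of $H^0(G_\Q,\OO(d))$ are algebraically independent over $\Q$.
\item Let $p\leq d$ be a prime, and let $h$ be the least integer with $4^h\geq D$. A datum has at most $D$ nonzero $Y_J$, so there are enough addresses.
\item Let $T$ be the set of monomials that divide $w_{i,s}a_{i,1}\cdots a_{i,h}$ or $a_{i,h+1}\cdots a_{i,2h}$ for some $i\in[d]$. Let $A\subset T$ be the set of variables occurring in them. Then $\#T\leq3d\,2^h\leq6d\sqrt D$ and $\#A=d(2h+1)$.
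\item For $J\subset[2h]$, let $T_J\subset T$ consist of $1$ and the monomials
\[
a_i^{J\cap[h]},\qquad w_{i,s}a_i^{J\cap[h]},\qquad a_i^{J\setminus[h]}\qquad(i\in[d]).
\]
\item All implied constants in $O(\cdot)$ are absolute.
\end{itemize}

We begin with the upper bound. The argument is Roitman's.

\begin{proposition}\label{prop:upper}
If $d\leq n-k$, then $\Tor(X)$ divides $d!$.
\end{proposition}
\begin{proof}
Fix a line $\ell_0\subset G_\CC$. Over any extension of $\CC$, every line of $G$ is rationally equivalent to $\ell_0$.

Let $P\in X(L)$, and choose a linear subspace $\PP^{n-k}_L\subset G_L$ through $P$. In affine coordinates on it centered at $P$, the equation of $X$ is $f_1+\dots+f_d$ with $f_i$ homogeneous of degree $i$. Since $d-1\leq n-k-1$, the scheme $\{f_1=\dots=f_{d-1}=0\}\subset\PP^{n-k-1}_L$ carries a zero-cycle of degree $(d-1)!$. A closed point of this scheme with residue field $L'$ gives a line $\ell$ with $X\cdot\ell=d[P]$ in $\CH_0(X_{L'})$. This also holds if $\ell\subset X_{L'}$.

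Pushing forward to $X_L$ gives $d!\,[P]=(d-1)!\,X\cdot\ell_0$. Applying this over the residue fields of closed points, we get $d!\,z=\deg(z)(d-1)!\,X\cdot\ell_0$ for every $z\in\CH_0(X_L)$.
\end{proof}

Next we give a condition under which $X$ degenerates to a divided power hypersurface.

\begin{definition}\label{def:admissible}
Consider a datum on the big cell and a total order on its normal coordinates. Let $I$ be the ideal that they generate. Let $t$ be a monomial in the parameters and $y$ a normal coordinate.
\begin{itemize}
\item The monomial $t$ is \textbf{available} if some element of $\Lambda$ is congruent to $t$ modulo $I$.
\item The monomial $ty$ is \textbf{available} if some element of $\Lambda$ is congruent modulo $I^2$ to $ty+\sum_{y'<y}g_{y'}y'$, where the $g_{y'}$ are polynomials in the parameters.
\end{itemize}
The datum is \textbf{admissible} if, for some order, the following hold:
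\begin{enumerate}
\item[(1)] every parameter is available;
\item[(2)] $tY_J$ is available whenever $Y_J\neq0$ and $t\in T_J$;
\item[(3)] every $y\in\cC$ is available, and $c_yy^d$ is zero or a product of $d$ available monomials.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:specialization}
If an admissible datum exists and $m=\Tor(X)$ is finite, then $m$ satisfies \eqref{eq:bound}.
\end{proposition}
\begin{proof}
Each of $a_i^JY_J^p$ and $w_{i,s}a_i^JY_J^p$ can be written as $(tY_J)(t'Y_J)Y_J^{p-2}$ with $t,t'\in T_J$. Thus $z_i$ and $w_{i,s}z_i$ are linear combinations of products of $p$ available monomials. We have $ps\leq d$, and $pl+1\leq d$ for $l<s$. With (1) and (3), this shows that the polynomial $f$ of \eqref{eq:f} is a $\Q$-linear combination of products of at most $d$ available monomials.

Number the normal coordinates $y_1<\dots<y_N$, and substitute $y_j\mapsto\epsilon^{2N+1-j}y_j$. A product of two normal coordinates acquires a higher power of $\epsilon$ than any single one. So each available monomial is the lowest order coefficient of the transform of an element of $\Lambda$. Hence there is $S\in H^0(G_\Q,\OO(d))\otimes\Q[\epsilon^{\pm1}]$ whose transform lies in $f+\epsilon\,\Q[\epsilon][\A^D]$.

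Choose $S'\in H^0(G_K,\OO(d))$ with coefficients algebraically independent over $\Q$. The transform of $S+\epsilon S'$ defines a flat hypersurface $\mathcal U\subset\A^D_{K[[\epsilon]]}$ with special fiber $U$. Let $K'$ be the field of Puiseux series over $K$, and let $X'=\{S+\epsilon S'=0\}\subset G_{K'}$. Then $\mathcal U_{K'}\cong X'\cap\A^D$. The field $K'$ is algebraically closed with the cardinality of $\CC$, and the coefficients of $S+\epsilon S'$ are algebraically independent over $\Q$. So some isomorphism $K'\cong\CC$ carries $X'$ to $X$.

Let $\sigma\in U(F)$ be as in Proposition \ref{prop:estimate}(b). By Hensel's lemma it lifts to $\tilde\sigma\in\mathcal U(F[[\epsilon]])$. Choose a point $o\in X'(K')$ outside the big cell. Over the field of Puiseux series over $F$, we have $m([\tilde\sigma]-[o])=0$ on $X'$. Restricting to the big cell, we find that $m[\tilde\sigma]=0$ in $\CH_0(\mathcal U_{F((\epsilon^{1/e}))})$ for some $e$. The specialization homomorphism of \cite[Section 20.3]{F98}, which does not require properness, gives $m[\sigma]=0$ in $\CH_0(U_F)$. Theorem \ref{thm:model} now applies.
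\end{proof}

It remains to construct admissible data. By a \textbf{list} we mean a sequence $m_0=1,m_1,\dots,m_M$ of monomials in the parameters such that $m_1,\dots,m_r$ are the parameters. Repetitions are allowed.

\begin{proposition}\label{prop:three}
There is an absolute constant $C_0$ such that, for $k\geq3$ and $D\geq C_0d^2\log d$, there is an admissible datum with $\cC=B=\emptyset$.
\end{proposition}
\begin{proof}
Here $r=d(2h+s)$. Form a list from the parameters $x$, the elements of $T$, and the powers $x^{2^l}$ with $l\leq\lambda$, in order of increasing degree. Every $m_j$ with $j>r$ is a product of two earlier terms. We may assume $d\leq\sqrt D$, so that $h$ and $\lambda$ are $O(\log D)$. Then
\[
M\leq6d\sqrt D+r(\lambda+1)=O\bigl(d\sqrt D+d^2\log D+\sqrt D\log^2D\bigr).
\]
Thus $M\leq D/25$ if $C_0$ is large.

Divide the rows into three groups of nearly equal size, and do the same for the columns. Each diagonal block has at least $\lfloor k/3\rfloor\lfloor(n-k)/3\rfloor\geq D/25$ entries. In the diagonal block $c\in[3]$, choose distinct entries $u^c_1,\dots,u^c_M$, and put $u_0^c=1$. Call all other entries of the matrix spare.

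We identify the parameters with $u^1_1,\dots,u^1_r$. The normal coordinates are the spare entries, followed by the differences $y^c_j=u^c_j-m_j$ with $j\in[M]$ and with $c\neq1$ or $j>r$. The differences are ordered first by $j$ and then by $c$.

A product of entries $u^c_j$ from distinct diagonal blocks is congruent modulo $I^2$, up to sign, to the minor through these entries. Indeed, every other term of that minor contains two spare entries. Hence all $m_jm_l$ are available. We claim that $m_ly$ is available for every normal coordinate $y$ and every $0\leq l\leq M$.
\begin{itemize}
\item If $y=y^1_j$, write $m_j=m_{j'}m_{j''}$ with $j',j''<j$, and use $(u^1_j-u^1_{j'}u^2_{j''})u^3_l$.
\item If $y=y^c_j$ and $\{c,c'\}=\{2,3\}$, use $(u^c_j-u^1_j)u^{c'}_l$.
\item If $y$ is a spare entry in the block $(c,c')$, choose $c''\notin\{c,c'\}$. Use the minor through $y$ and $u^{c''}_l$, or $y$ itself if $l=0$.
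\end{itemize}
The list contains $T$ and all $x^\kappa$. So any choice of $y_*$ and of addresses is admissible.
\end{proof}

For $k=2$ there is no third block, and the first normal coordinates have few available multiples. We put these coordinates in the core.

\begin{proposition}\label{prop:two}
There is an absolute constant $C_0$ such that, for $k=2$ and $n\geq C_0d^9$, there is an admissible datum. If $d\geq4$, it can be chosen with $\nu=3$.
\end{proposition}
\begin{proof}
We construct the datum for $d\geq4$. For smaller $d$, use the same construction and replace all $c_y$ by $0$.

Step 1. We attach coordinates to any list with $2M\leq n-2$. Write $2M$ of the columns of the matrix as $(u_j,\xi^1_j)$ and $(\xi^2_j,v_j)$ for $j\in[M]$. Call the remaining columns and their entries spare. Put $u_0=v_0=1$, and identify the parameters with $u_1,\dots,u_r$. The normal coordinates are
\[
\xi^1_j,\quad\xi^2_j,\quad\xi^3_j=v_j-u_j\quad(j\in[M]),\qquad y_j=u_j-m_j\quad(r<j\leq M),
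\]
and the spare entries. The $\xi^c_j$ come first, in an order to be chosen in Step 4. They are followed by the $y_j$ with $j$ increasing, and then by the spare entries.

For $j>r$, call $t$ a \textbf{multiplier} of $m_j$ if $t=m_l$ and $m_jt=m_{j'}m_{j''}$ for some $l,j',j''<j$. The following monomials are available.
\begin{enumerate}
\item[(i)] All $m_jm_l$. Indeed, $u_jv_l\in\Lambda+I^2$ for $0\leq j,l\leq M$.
\item[(ii)] All $m_le$ and $m_le'$, where $(e,e')$ is a spare column. For $l>0$, use the minors $ev_l-e'\xi^2_l$ and $u_le'-\xi^1_le$.
\item[(iii)] All $\xi^c_j$, and $m_l\xi^c_j$ whenever $\xi^c_l<\xi^c_j$. The elements $u_l\xi^1_j-u_j\xi^1_l$, $v_l\xi^2_j-v_j\xi^2_l$, and $u_lv_j-u_jv_l$ lie in $\Lambda+I^2$. They are congruent modulo $I^2$ to $m_l\xi^c_j-m_j\xi^c_l$ for $c=1,2,3$, respectively.
\item[(iv)] All $ty_j$, where $t$ is a multiplier of $m_j$. Use $u_jv_l-u_{j'}v_{j''}$.
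\end{enumerate}

Step 2. Let $\beta$ be the least integer with $\beta\geq20$ and $\beta^2\geq\#A\cdot\#T$. Then $\#A\leq\beta$ and $\binom{\beta-1}{3}\geq2\beta^2$. Let $B=\{b_1,\dots,b_\beta,g_1,g_2,g_3\}$, and write $b_0=1$. After the parameters, the list continues with three segments:
\begin{enumerate}
\item[(I)] the $b_ib_j$ with $1\leq i<j\leq\beta$, with $j$ increasing;
\item[(II)] the $ab_i$ with $a\in A$ and $i\in[\beta]$;
\item[(III)] the $at$ with $a\in A$ and $t\in T\setminus\{1\}$, with $\deg t$ increasing.
\end{enumerate}
Each $t\in T\setminus\{1\}$ is a parameter or occurs in (III) before $at$. So all these terms have the multiplier $1$. We put their coordinates $y_j$ in the core, and choose the coefficients $c_y$ as follows.

In (I), the term $b_ib_j$ has the multiplier $b_l$ for $l<j$ and $l\neq i$, since $(b_ib_j)b_l=b_j(b_ib_l)$. We give it the coefficient
\[
1\ \text{ if }(i,j)=(1,2),\qquad b_{i-1}b_{j-1}\ \text{ if }i\leq j-2,\qquad b_{j-3}b_{j-2}\ \text{ if }i=j-1\geq2.
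\]
These monomials are squarefree, pairwise distinct, and of degree at most $2$.

In (II), the term $ab_i$ has all $b_l$ with $l\neq i$ as multipliers, since $(ab_i)b_l=a(b_ib_l)$. In (III), the term $at$ has all $b_l$ as multipliers, since $(at)b_l=t(ab_l)$. These two segments have at most $2\beta^2$ terms in total. We can therefore give them, one after another, distinct coefficients that are products of three distinct multipliers among $b_1,\dots,b_\beta$. By (iv), condition (3) of Definition \ref{def:admissible} holds for all coordinates of this step.

Step 3. We complete the list. For each parameter $x$, and for $l=0,\dots,\lambda-1$ in turn, put $q=x^{2^l}$ and do the following. Reserve a new address $J$. For each $t\in T_J\setminus\{1\}$, write $t=t_1\cdots t_e$ with $t_i\in A$, and append
\[
qt_1,\quad qt_1t_2,\quad\dots,\quad qt .
\]
Then append $q^2$, and give its coordinate $y_j$ the address $J$. None of the coordinates of this step belongs to the core.

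The term $q^2$ has every $t\in T_J$ as a multiplier, since $q^2t=q(qt)$. Every other new term has the form $am'$, with $a\in A$ and $m'$ an earlier term. It has every $t\in T$ as a multiplier, since $(am')t=m'(at)$. The list now contains all $x^\kappa$.

Step 4. For each $c\in[3]$, order the coordinates $\xi^c_j$ so that the corresponding terms $m_j$ begin with
\[
g_c,\ b_1,\ \dots,\ b_\beta,\ \text{one occurrence of each }t\in T\setminus\{1\}.
\]
Put these initial coordinates in the core. The one belonging to $g_c$ gets the coefficient $0$. The one belonging to $b_j$ gets $g_cb_{j-1}$. Those belonging to $T\setminus\{1\}$ get $g_c$ times distinct squarefree cubic monomials in $b_1,\dots,b_\beta$.

These coefficients have at most four factors, so (3) follows from (iii) and $d\geq4$. The factors $g_c$ ensure that all nonzero coefficients chosen in Steps 2 and 4 are distinct. The core is now complete, and $\nu=3$. Its indexing set depends only on $\beta$, $A$, and $T$. So the parameters $w_{y,l}$, and with them $r$ and $\lambda$, can be fixed before the list is formed.

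Choose $y_*$ and the remaining addresses arbitrarily. Condition (1) follows from (i). Condition (2) follows from (i) for the powers $x^\kappa$, and from (ii) for the spare entries. It follows from (iii) for the $\xi^c_j$ outside the core, and from (iv) and Step 3 for the $y_j$ outside the core.

Step 5. It remains to check that the list fits. Since $D=2(n-2)$, we have $h=O(\log n)$ and
\[
\beta^2=O(d^2\sqrt n\log n),\qquad\#\cC=O(\beta^2),\qquad r=O(d\beta^2),\qquad\lambda=O(\log n).
\]
Whatever addresses are reserved, $M$ is at most
\[
r+3\beta^2+r\lambda\bigl(3d(h+1)+1\bigr)=O(d^4\sqrt n\log^3n)=O(n^{17/18}\log^3n).
\]
If $C_0$ is large, this number is at most $(n-2)/2$. Then also $r\lambda\leq D\leq4^h$, so the reservations in Step 3 are possible.
\end{proof}

We can now prove Theorem \ref{thm:intro}, together with the partial results in the excluded degrees.

\begin{theorem}\label{thm:main}
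There is an absolute constant $C_0$ such that the following hold for a very general hypersurface $X\subset\Gr_\CC(k,n)$ of degree $d\geq2$, where $2\leq k\leq n/2$.
\begin{enumerate}
\item[(a)] Let $k=2$ and $n\geq C_0d^9$. Then $\Tor(X)$ divides $d!$, and it equals $d!$ if $d\geq5$ and $d\neq8$. For $d=3$, $4$, and $8$, it is divisible by $2$, $6$, and $8!/2$, respectively.
\item[(b)] Let $k\geq3$ and $k(n-k)\geq C_0d^2\log d$. Then $\Tor(X)=d!$.
\end{enumerate}
\end{theorem}
\begin{proof}
For large $C_0$, we have $n-k\geq\sqrt D\geq d$ in both cases. So $m=\Tor(X)$ divides $d!$ by Proposition \ref{prop:upper}. Let $p\leq d$ be a prime.

(a) For $d\geq4$, Propositions \ref{prop:specialization} and \ref{prop:two} give
\[
v_p(m)\geq v_p(d!)-\Bigl\lfloor\frac{3v_p(d)}{d-1}\Bigr\rfloor .
\]
Let $d\geq5$ and $d\neq8$, and put $v=v_p(d)$. We check that $3v<d-1$. This is clear for $v\leq1$. If $v=2$, then $d\geq9$. If $v=3$, then $d\geq24$. If $v\geq4$, then $d-1\geq2^v-1>3v$. Hence $m=d!$.

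For $d=4$ and $d=8$, the correction term vanishes at odd primes, and at $p=2$ it equals $2$ and $1$, respectively. For $d=3$ and $p=2$, the correction term in \eqref{eq:bound} vanishes for every $\nu$. This gives the remaining assertions.

(b) Proposition \ref{prop:three} gives an admissible datum with $\nu=0$. By Proposition \ref{prop:specialization}, we have $v_p(m)\geq v_p(d!)$ for every $p\leq d$. Hence $m=d!$.
\end{proof}

\begin{corollary}\label{cor:unirational}
In the cases of Theorem \ref{thm:intro}, the variety $X$ is neither stably rational nor retract rational. Every dominant rational map $\PP^{\dim X}\dashrightarrow X$ has degree divisible by $d!$.
\end{corollary}
\begin{proof}
The torsion order is $1$ for stably or retract rational varieties, and it divides the degree of every such map. By Theorem \ref{thm:main}, it equals $d!>1$.
\end{proof}

\end{document}
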